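\documentclass{amsart}

\usepackage{amssymb, amsmath, amsthm, hyperref}

\title[Commuting vector fields in dimension 5]{Constructions of commuting vector fields in dimension five}
\author{Claude}
\date{Autonomous unpublished manuscript}


\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{question}[equation]{Question}
\newtheorem{remark}[equation]{Remark}

\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bM}{\mathbf{M}}

\begin{document}

\maketitle

We determine the closed simply connected five-manifolds that carry two commuting, everywhere independent vector fields. They are the ones whose second Betti number is odd, that is, the ones that carry two independent vector fields at all. The fields are built by surgeries along circles and tori. The same surgeries produce locally free actions of $\R^{n-3}$ on closed simply connected $n$-manifolds for every $n\geq 5$.

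\section{Introduction}

The rank of a closed manifold is the largest number of commuting, everywhere linearly independent vector fields on it. The invariant, and the problem of computing it, are due to Milnor. Lima \cite{Li} proved that a closed simply connected 3-manifold has rank one, although it is parallelizable, and Rosenberg \cite{Ro} obtained the same value for $S^2\times S^1$. The closed orientable 3-manifolds of rank two were classified by Rosenberg, Roussarie and Weil \cite{RRW}, and the $n$-manifolds of rank $n-1$ by Chatelet and Rosenberg \cite{CR}. Turiel and Viruel \cite{TV} showed that the rank need not be additive under products. A closed simply connected 4-manifold has positive Euler characteristic, and hence rank zero. For simply connected manifolds, the first dimension left open is therefore five. There the 2-torus cannot act locally freely (Remark \ref{R:tori}), and we know of no earlier example of rank greater than one.

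Our aim is to show that Lima's phenomenon disappears in dimension five: the only obstruction to two commuting independent fields is Atiyah's obstruction \cite{At} to two independent fields. Several ingredients are borrowed. Passing from one local circle action to another one that commutes with it is the mechanism of the polarized structures of Cheeger and Gromov \cite{CG}, which Paternain and Petean \cite{PP} studied on simply connected 5-manifolds. Commuting frames that turn along a family of tori are familiar from dimension three \cite{RRW}. Our two surgeries are those given by Asimov's round handles \cite{As}, and the resulting manifolds are recognized by the classification of Smale \cite{Sm} and Barden \cite{Ba}. We prove the following.

\begin{itemize}
\item A closed simply connected 5-manifold has rank at least two if and only if its second Betti number is odd (Theorem \ref{T:main}). This applies, for instance, to $S^2\times S^3$.
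\item A principal $T^k$-bundle, $k\geq 1$, over a closed oriented 4-manifold with even nonnegative Euler characteristic has rank at least $k+1$ (Theorem \ref{T:bundles}). In particular, $S^3\times S^3$ has rank at least three.
\item For every $n\geq 5$, some closed simply connected $n$-manifold has rank at least $n-3$. Torus actions never give more than $n-4$.
\item Every finitely presented group is the fundamental group of a closed 5-manifold of rank at least two.
\end{itemize}

The first result gives the exact rank of a simply connected 5-manifold unless $b_2$ is odd and $w_2$ has an integral lift. In that case the rank is two or three, and we do not decide which.

Section \ref{S:2} recalls the known obstruction and introduces an integer, the defect, which counts the singularities of two commuting fields when the first one generates a circle action. The surgeries, and the other modifications that we need, are collected in Section \ref{S:3}. A model on $S^1\times S^4$ is built in Section \ref{S:4.1}. It is used in Section \ref{S:4.2} to remove any even nonnegative defect without changing the manifold, and the results on torus bundles follow in Section \ref{S:4.3}. Torsion is added to the second homology group in Sections \ref{S:5.1} and \ref{S:5.2}, and the main theorem is proved in Section \ref{S:5.3}. Section \ref{S:6} lists two open questions.

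\section{Commuting vector fields}\label{S:2}

Manifolds and vector fields are $C^\infty$. We write $S^1=\R/\Z$, and $D^k$ for the closed unit ball. Homology has integer coefficients. The class $w_2(M)$ is regarded as a homomorphism $H_2(M)\to\Z/2$.

\begin{definition} \emph{Span and rank}. The \emph{span} of a closed manifold is the largest number of everywhere linearly independent vector fields on it. The \emph{rank} is the largest number of such fields that commute pairwise. Equivalently, it is the largest $k$ for which $\R^k$ acts locally freely.
\end{definition}

The rank is at most the span, and the span is constrained as follows.

\begin{theorem}\label{T:atiyah} \cite{At} \emph{The semicharacteristic}. If a closed oriented manifold of dimension $4q+1$ has span at least two, then the sum $b_0+b_2+\cdots+b_{4q}$ of its real Betti numbers of even degree is even.
\end{theorem}

For a simply connected 5-manifold, this sum is $1+b_2$.

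\begin{remark}\label{R:tori} Torus actions do not suffice. \emph{Suppose that $T^k$, $k\geq 1$, acts locally freely on a closed simply connected manifold of dimension $n\geq 4$. The quotient $O$ is a closed orientable orbifold with $b_1(O)=0$, and the Leray spectral sequence embeds $H^1(T^k;\Q)$ in $H^2(O;\Q)$. Poincar\'e duality excludes $\dim O=3$, and $\dim O\leq 2$ would give $k\leq 1$ and $n\leq 3$. Thus $k\leq n-4$.}
\end{remark}

We will begin with commuting fields that are dependent somewhere. In the next definition, $M$ is a closed oriented 5-manifold, possibly disconnected.

\begin{definition} \emph{Pairs, domains and defects}. A \emph{pair} on $M$ is an ordered pair $(X,Y)$ of commuting vector fields. A point is \emph{singular} if $X$ and $Y$ are linearly dependent there. A \emph{domain} is a connected open set $U\subset M$, invariant under the flow of $X$, with the following two properties.
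\begin{enumerate}
\item The flow of $X$ is a free action of $\R/\ell\Z$ on $U$, for some number $\ell>0$ called the \emph{period}.
\item The singular points in $U$ form a compact set.
\end{enumerate}
The \emph{orbits} of $U$ are the orbits of $X$, and its \emph{base} is the connected oriented 4-manifold $B$ of orbits. The field $Y$ descends to a field $\overline{Y}$ on $B$, whose zeros are the orbits of singular points. The \emph{defect} $d(U)\in\Z$ is the total index of $\overline{Y}$, computed after a generic compactly supported perturbation.
\end{definition}

A domain is not required to be invariant under the flow of $Y$.

\begin{example}\label{E:bundle} \emph{Circle bundles}. Let $M$ be a principal circle bundle over a closed connected oriented 4-manifold $W$. Let $X$ generate the action, and let $Y$ be the horizontal lift of a vector field on $W$. Then $(X,Y)$ is a pair, and $M$ is a domain of defect $\chi(W)$.
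\end{example}

\section{Modifications and surgeries of pairs}\label{S:3}

This section contains all the operations that will be performed on pairs, and the theorem that identifies their outcome.

\subsection{Changing the second field} Inside a domain, $Y$ is as flexible as a vector field on the base.

\begin{lemma}\label{L:change} Let $U$ be a domain with base $B$.
\begin{enumerate}
\item Let $K\subset B$ be compact, and let $Y_0$ be an $X$-invariant field defined near the preimage of $K$. Then $Y$ can be changed in a compact subset of $U$ so that it equals $Y_0$ over $K$, and so that $U$ is still a domain with the same defect. The field is not changed at points where it already equals $Y_0$.
\item Suppose that $d(U)=0$. Let $K\subset B$ be a closed set, possibly empty, on which $\overline{Y}$ has no zero, and such that $B-K$ is connected. Then $Y$ can be changed over a compact subset of $B-K$ so that no singular point remains in $U$.
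\end{enumerate}
\end{lemma}

\begin{proof} For (1), take $(1-\psi)Y+\psi Y_0$, where $\psi$ is the pullback of a cutoff function on $B$. This field commutes with $X$, and a compactly supported change does not affect the total index. For (2), perturb $\overline{Y}$ in $B-K$ so that it has finitely many zeros, all nondegenerate. They lie in an embedded ball in $B-K$, and their indices add up to zero. By Hopf's degree theorem, they can be removed by a change inside that ball. Lift the change horizontally to $U$.
\end{proof}

\subsection{Turning loops into orbits} We use coordinates $(\theta_1,\theta_2,p)$ on $T^2\times D^3$, and write $\partial_i=\partial/\partial\theta_i$.

\begin{lemma}\label{L:loop} Let $U$ be a domain of period $\ell$, and let $\lambda$ be a loop in $U$. After a change of the pair in a compact subset of $U$, there is an embedded $N=T^2\times D^3\subset U$ with the following properties.
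\begin{enumerate}
\item The $\theta_1$-circles are orbits of the original field $X$, and the $\theta_2$-circles are freely homotopic to $\lambda$ in $U$.
\item On $N$ we have
\[
X=\ell^{-1}\cos\varphi\,\partial_1+\sin\varphi\,\partial_2,\qquad Y=-\ell^{-1}\sin\varphi\,\partial_1+\cos\varphi\,\partial_2,
\]
where $\varphi=\varphi(|p|)$ equals $\pi/2$ for $|p|\leq 1/3$ and $0$ for $|p|\geq 2/3$.
\item The sets $U'=\{|p|<1/3\}$ and $U''=U-\{|p|\leq 2/3\}$ are domains. They have periods $1$ and $\ell$, and defects $0$ and $d(U)$. All the singular points in $U$ lie in $U''$.
\end{enumerate}
\end{lemma}

\begin{proof} Perturb $\lambda$ so that it projects to an embedded circle in the base. This circle has a neighborhood $S^1\times D^3$, since the base is orientable. Let $N$ be its preimage, trivialized so that $X=\ell^{-1}\partial_1$ and $\lambda$ is the $\theta_2$-circle $\{\theta_1=0,\ p=0\}$. As a first step, use Lemma \ref{L:change}(1) to arrange $Y=\partial_2$ on $N$. As a second step, replace the pair on $N$ by the fields in (2). These are independent. They commute, because they are translation fields on each torus $T^2\times\{p\}$. Property (3) follows, since removing a tubular neighborhood of a circle does not disconnect a 4-manifold.
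\end{proof}

Either of the two fields may provide the circle action.

\begin{corollary}\label{C:loop} Let $R$ be a connected open set without singular points, on which the flow of $X$, or the flow of $Y$, is a free circle action. Let $c$ be an orbit of this action, and let $\lambda$ be a loop in $R$. The pair can be changed in a compact subset of $R$, without creating singular points, so that $R$ contains a domain whose orbits are freely homotopic to $\lambda$. This domain is an open tubular neighborhood of a torus whose two circle factors are freely homotopic to $c$ and $\lambda$.
\end{corollary}

\begin{proof} In the case of $X$, apply Lemma \ref{L:loop}, and clear $U''$ of singular points by Lemma \ref{L:change}(2). The required domain is $U'$. In the case of $Y$, apply to the pair $(Y,X)$ only the first step of the preceding proof, followed by Lemma \ref{L:change}(2) with $K$ the image of $N$. Then $X=\partial_2$ on $N$, and the required domain is the interior of $N$.
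\end{proof}

\subsection{Round surgeries} Let $U_1,U_2\subset M$ be disjoint domains of the same period, and choose orbits $c_i\subset U_i$. Remove invariant open tubular neighborhoods of $c_1$ and $c_2$, and call the remaining manifold $C$. Identify its two boundary components $S^1\times S^3$ by the identity on the circle and an orthogonal map on the sphere, chosen so that the result $M'$ is oriented. We call $M'$ the \emph{sum along $U_1$ and $U_2$}, and the identified hypersurface its \emph{neck}. When the two domains lie in different components of $M$, the periods can always be made equal by multiplying $X$ by a constant on one component.

\begin{lemma}\label{L:sum} The sum $M'$ carries a pair that agrees with the given one outside a compact subset of $U_1\cup U_2$. What remains of $U_1$ and $U_2$ forms a single domain, of defect $d(U_1)+d(U_2)-2$. Moreover, the following hold.
\begin{enumerate}
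\item If $M$ has two components $M_1\supset U_1$ and $M_2\supset U_2$, then $\pi_1(M')$ is obtained from $\pi_1(M_1)\ast\pi_1(M_2)$ by setting $c_1=c_2$. If $M$ is connected, then $\pi_1(M')$ is obtained from $\pi_1(M)$ by adding a generator $s$, dual to the neck, and the relation $sc_1s^{-1}=c_2$.
\item If $[c_1]-[c_2]$ has infinite order in $H_1(M)$, then there is an isomorphism $H_2(M')\cong H_2(M)$ that preserves $w_2$.
\end{enumerate}
\end{lemma}

\begin{proof} Take coordinates $(\theta,q)\in S^1\times D^4$ around $c_i$, with $X=\ell^{-1}\partial_\theta$. By Lemma \ref{L:change}(1), we may assume that $Y$ is the Euler field $\sum q_j\,\partial/\partial q_j$ around $c_1$, and its negative around $c_2$. Both zeros have index $+1$, because the base has even dimension. An inversion in the variable $q$, composed with an orthogonal map, preserves $X$ and reverses the Euler field. So the pairs match when we glue, and the two zeros have been deleted.

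The circles have codimension four, so the inclusion $C\to M$ is an isomorphism on $H_1$, on $H_2$, and on the fundamental group of each component. Now (1) is van Kampen's theorem. For (2), use the exact sequence
\[
0=H_2(S^1\times S^3)\to H_2(C)\to H_2(M')\to H_1(S^1\times S^3)\to H_1(C).
\]
The last map sends a generator to $[c_1]-[c_2]$, so $H_2(C)\to H_2(M')$ is an isomorphism. Both $w_2(M)$ and $w_2(M')$ restrict to $w_2(C)$.
\end{proof}

The second surgery takes place along a torus, and it raises the defect.

\begin{lemma}\label{L:torus} In the situation of Lemma \ref{L:loop}, remove $\{|p|<1/4\}$ from $N$, and glue in $D^2\times S^1\times S^2$ so that the $\theta_1$-circles bound the disks. The pair extends, and $U'$ is replaced by a domain of defect $2$.
\end{lemma}

\begin{proof} On $U'$ we have $X=\partial_2$ and $Y=-\ell^{-1}\partial_1$. Extend $X$ as the rotation of $S^1$, and $Y$ as a rotation of $D^2$. On the compact piece $D^2\times S^2$ of the new base, $\overline{Y}$ is tangent to the boundary and has no zero there. Its total index is therefore $\chi(D^2\times S^2)=2$.
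\end{proof}

\subsection{Passing through a wall} Lemma \ref{L:loop} applies only to loops that stay in one domain. We will need an orbit along a loop that leaves a domain and enters it again with a different circle action.

\begin{definition} \emph{Walls}. A \emph{wall} for a domain $U$ is an embedded $V=T^2\times D^2\times[0,1]$, with coordinates $(\theta,u,r)$, that satisfies two conditions.
\begin{enumerate}
\item For some $0<\delta<1/2$, we have $V\cap U=\{r<\delta\}\cup\{r>1-\delta\}$.
\item On $V$ we have $X=a(r)$ and $Y=b(r)+\kappa\rho$. Here $a(r)$ and $b(r)$ are linearly independent translation fields of $T^2$, $\kappa$ is a constant, and $\rho$ generates the rotation of $D^2$ with period one.
\end{enumerate}
A \emph{crossing loop} is the union of an arc in $V$, joining the two components of $V\cap U$, with an arc in $U$.
\end{definition}

\begin{proposition}\label{P:wall} Suppose that a pair on $M$ has no singular points, and that one of its domains has a wall. Then $M$ carries a pair without singular points, together with a domain whose orbits are freely homotopic to a crossing loop.
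\end{proposition}

\begin{proof} We will make $Y$ generate a free circle action near a crossing loop, and then apply Corollary \ref{C:loop}. Let $U$, $V$ and $\delta$ be as in the definition, let $B$ be the base of $U$, and set $A=\{1/3\leq|u|\leq 2/3\}$.

We first work inside the wall. Choose a function $\psi(|u|,r)$ with values in $[0,1]$ and compact support in $\{0<|u|<1,\ 0<r<1\}$, equal to $1$ on $A\times[\delta/2,1-\delta/2]$. Replace $Y$ by $(1-\psi)Y+\psi\rho$. The group $T^2\times SO(2)$ acts on $V$, and both fields are linear combinations of its generators with invariant coefficients. Hence they still commute. They are also independent. Indeed, where $\psi<1$, the $T^2$-component $(1-\psi)b(r)$ of $Y$ is independent of $a(r)$, and where $\psi=1$, we have $Y=\rho\neq 0$.

Next we extend $\rho$ along an arc in $U$. On each component of $V\cap U$, the vector $\ell a(r)$ is a primitive element of $\Z^2$, and so it is constant. These components thus project to closed subsets
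\[
V_0=S^1\times D^2\times[0,\delta),\qquad V_1=S^1\times D^2\times(1-\delta,1]
\]
of $B$, with coordinates $(\sigma,u,r)$. Each $V_i$ has connected frontier in $B$, so $B-(V_0\cup V_1)$ is connected. Join the face $r=0$ of $V_0$ to the face $r=1$ of $V_1$ by an arc through this complement. Thicken the arc, and prolong it into $V_0$ and $V_1$, to obtain an embedded
\[
H=J\times\{|u|\leq 3/4\}\times I\subset B,
\]
where $J\subset S^1$ is a short interval and $I$ is an interval. We require that $H$ meet $V_0$ in $\{\sigma\in J,\ |u|\leq 3/4,\ r\leq 3\delta/4\}$, that it meet $V_1$ in the analogous set, and that the coordinate $u$ of $H$ agree with that of $V_i$ on these sets. This is possible because $J$ may be reversed at one end if the orientations demand it.

The two sets $H\cap V_i$ are contractible. Hence the circle bundle over $H$ has a trivialization that agrees over them with trivializations coming from splittings of $T^2$. Rotating $u$ now extends $\rho$ to a circle action, commuting with $X$, on the union of $V$ and the preimage of $H$. After shrinking $J$ slightly, we may assume that $\rho$ is defined near the preimage of $H\cap\{u\in A\}$. Consider the closed set
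\[
K=\Big(H\cup\big(V_0\cap\{r\geq\delta/2\}\big)\cup\big(V_1\cap\{r\leq 1-\delta/2\}\big)\Big)\cap\{u\in A\}\subset B.
\]
Over the part of $K$ outside $H$ we already have $Y=\rho$. Lemma \ref{L:change}(1), applied to the compact set $H\cap\{u\in A\}$, makes $Y=\rho$ over all of $K$. The defect of $U$ is still zero, and $\overline{Y}$ has no zero on $K$.

The set $B-K$ is connected. To see this, note that the points of $V_0\cup H\cup V_1$ with $|u|<1/3$ form a connected set. Those with $|u|>2/3$ can be joined to the connected set $B-(V_0\cup H\cup V_1)$. The remaining points of $B-K$ lie on disks $\{\sigma\}\times D^2\times\{r\}$ with $\sigma\notin J$, and with $r<\delta/2$ or $r>1-\delta/2$. These disks miss $K$, and they join the first two sets. By Lemma \ref{L:change}(2), we can remove all the singular points while keeping $Y=\rho$ over $K$.

Let $R$ be the interior of the union of $T^2\times A\times[\delta/2,1-\delta/2]$ with the preimage of $K$. This set is connected, and the flow of $Y=\rho$ is a free circle action on it. It contains a crossing loop, which runs through $V$ and returns over $H$. Corollary \ref{C:loop} completes the proof.
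\end{proof}

\subsection{The classification of simply connected 5-manifolds} We use the following notation from \cite{Ba}. The manifolds $\bM_m$, $1<m<\infty$, are spin and have $H_2\cong(\Z/m)^2$, and $\bM_\infty=S^2\times S^3$. The manifolds $\bX_j$, $0<j<\infty$, are not spin and have $H_2\cong(\Z/2^j)^2$. The Wu manifold $\bX_{-1}=SU(3)/SO(3)$ is not spin and has $H_2\cong\Z/2$. Finally, $\bX_0=S^5$, and $\bX_\infty$ is the nontrivial $S^3$-bundle over $S^2$. All of them are closed and simply connected.

\begin{theorem}\label{T:barden} \cite{Sm, Ba} \emph{Classification}. Two closed simply connected 5-manifolds are diffeomorphic if and only if there is an isomorphism of their second homology groups that preserves $w_2$. Each such manifold is a connected sum
\[
\bX_j\#\bM_{m_1}\#\cdots\#\bM_{m_s},\qquad -1\leq j\leq\infty,\quad s\geq 0,\quad 1<m_i\leq\infty.
\]
\end{theorem}

\section{Removing singular points}\label{S:4}

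By Lemma \ref{L:sum}, a sum with a domain of defect zero lowers the defect by two. We look for a summand that does so without any effect on the topology.

\subsection{A pair on $S^1\times S^4$}\label{S:4.1} Start with the pair of Example \ref{E:bundle} on the trivial bundle $S^1\times S^4$. The whole manifold is a domain of period one and defect two. Apply Lemma \ref{L:loop} to a contractible loop. This gives two domains of period one. The domain $U'$ has defect zero and contractible orbits. The domain $U''$ has defect two, and its orbits are circles $S^1\times\{pt\}$.

Let $G$ be the sum along $U'$ and $U''$. The two domains merge into a domain $U$ of defect $0+2-2=0$. By Lemma \ref{L:change}(2), the manifold $G$ carries a pair without singular points.

The last two changes of the pair took place in compact subsets of $U'\cup U''$ and of $U$. So, for small $\eta>0$, the formulas of Lemma \ref{L:loop}(2) still hold on the shell $1/3-\eta\leq|p|\leq 2/3+\eta$. Choose a disk $D^2\subset S^2$. The part of the shell where $p/|p|\in D^2$ is a wall for $U$, with $\kappa=0$ and with $r$ an affine function of $|p|$. The neck separates the two ends of this wall within $U$, and it misses the wall. Hence every crossing loop has intersection number $\pm 1$ with the neck.

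\begin{proposition}\label{P:model} The manifold $S^1\times S^4$ carries a pair without singular points, together with a domain whose orbits generate the fundamental group.
\end{proposition}

\begin{proof} We identify $G$. The exterior of an orbit of $U''$ in $S^1\times S^4$ is $S^1\times D^4$. An orbit of $U'$ is contractible in this exterior, and so it is isotopic to a standard circle in a ball. The exterior of the two orbits is thus the interior connected sum
\[
(S^1\times D^4)\#(D^2\times S^3).
\]
Identifying its two boundary components gives
\[
G\cong\big((S^1\times D^4)\cup_\partial(D^2\times S^3)\big)\#(S^1\times S^4).
\]
The gluing map is a linear bundle map of $S^1\times S^3$, and such a map extends over $S^1\times D^4$. The first summand is therefore $S^5$, and $G\cong S^1\times S^4$. A crossing loop meets the neck algebraically once, so it generates $\pi_1(G)\cong\Z$. Now apply Proposition \ref{P:wall}.
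\end{proof}

\subsection{Domains of even defect}\label{S:4.2} The orbits in Proposition \ref{P:model} are isotopic to $S^1\times\{pt\}$, up to orientation. This is what makes the model invisible in a sum.

\begin{theorem}\label{T:remove} Let $U$ be a domain whose defect is even and nonnegative. The pair can be changed in a compact subset of $U$ so that it has no singular points in $U$.
\end{theorem}

\begin{proof} We use induction on $d=d(U)$. The case $d=0$ is Lemma \ref{L:change}(2). If $d\geq 2$, form the sum of $M$ and $S^1\times S^4$ along $U$ and the domain of Proposition \ref{P:model}. This replaces a tube $S^1\times D^4\subset U$ by the exterior of an orbit in $S^1\times S^4$. That exterior is again $S^1\times D^4$. By the uniqueness of tubular neighborhoods, the gluing map is isotopic to a linear bundle map of $S^1\times S^3$, and so it extends over $S^1\times D^4$. Hence the sum is identified with $M$ by a diffeomorphism that is the identity outside a slightly larger tube.

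In this way we obtain a new pair on $M$, equal to the old one outside a compact subset of $U$. By Lemma \ref{L:sum}, its singular points in $U$ all lie in a domain of defect $d-2$ contained in $U$. The induction hypothesis applies to that domain.
\end{proof}

\subsection{Torus bundles over four-manifolds}\label{S:4.3} Since Theorem \ref{T:remove} is local, it can be multiplied by a torus.

\begin{theorem}\label{T:bundles} Let $W$ be a closed connected oriented 4-manifold whose Euler characteristic is even and nonnegative, and let $k\geq 1$. The total space $P$ of any principal $T^k$-bundle over $W$ has rank at least $k+1$.
\end{theorem}

\begin{proof} Choose a vector field $\xi$ on $W$ with exactly $\chi(W)$ zeros, each of index $+1$. Place them two by two in the interiors of disjoint balls $\Delta_i$. Trivialize $P$ as $T^{k-1}\times S^1\times\Delta_i$ over each ball, and choose a connection that is trivial there. The $k$ generators of the action and the horizontal lift of $\xi$ commute, and they are independent outside the fibers over the zeros.

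The set $S^1\times\operatorname{int}\Delta_i\subset S^1\times W$ is a domain of defect two for the pair $(\partial_\theta,\xi)$. Theorem \ref{T:remove} gives a pair on $S^1\times\Delta_i$ that has no singular points and equals $(\partial_\theta,\xi)$ near the boundary. Over $\Delta_i$, use this pair together with the $k-1$ generators of $T^{k-1}$.
\end{proof}

\begin{corollary} The following hold.
\begin{enumerate}
\item The rank of $S^2\times S^3$ is at least two, and the rank of $S^3\times S^3$ is at least three.
\item For every $n\geq 5$, there is a closed simply connected $n$-manifold of rank at least $n-3$.
\item Every finitely presented group is the fundamental group of a closed 5-manifold of rank at least two.
\end{enumerate}
\end{corollary}

\begin{proof} The manifolds in (1) are principal bundles over $S^2\times S^2$, with fibers $S^1$ and $T^2$. For (2), take $W=q\,\CP^2$ with $q\geq n-4$ even, and a $T^{n-4}$-bundle whose Chern classes are part of a basis of $H^2(W)$. Its total space is simply connected. For (3), start with a closed oriented 4-manifold that has the given fundamental group. Blow it up at least once, until its Euler characteristic is even and nonnegative. Take the circle bundle whose Euler class is dual to an exceptional sphere. Its fiber is contractible in the total space, so the fundamental group is unchanged.
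\end{proof}

\section{Simply connected five-manifolds}\label{S:5}

Circle bundles account for the simply connected 5-manifolds with torsion-free homology. The other summands in Theorem \ref{T:barden} will be added by means of the following pieces.

\begin{definition} \emph{Blocks}. Let $L$ be a closed simply connected 5-manifold. A \emph{block for $L$} is a closed connected oriented 5-manifold $Z$ with a pair and a domain, called its \emph{attaching domain}, such that the following hold.
\begin{enumerate}
\item The attaching domain contains no singular points. Its orbits normally generate $\pi_1(Z)$, and they have infinite order in $H_1(Z)$.
\item There is an isomorphism $H_2(Z)\cong H_2(L)$ that preserves $w_2$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{L:block} Let $U$ be a domain in a closed simply connected 5-manifold $M$, and let $Z$ be a block for $L$. The sum of $M$ and $Z$ along $U$ and the attaching domain is diffeomorphic to $M\#L$. The merged domain has defect $d(U)-2$.
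\end{lemma}

\begin{proof} By Lemma \ref{L:sum}, the sum is simply connected, and its second homology group and $w_2$ are those of $M\#L$. Apply Theorem \ref{T:barden}.
\end{proof}

\subsection{The summands $\bM_m$ and $\bX_j$}\label{S:5.1} Fix $\varepsilon\in\{0,1\}$ and an integer $m\geq 2$. When $\varepsilon=1$, assume that $m=2^j$. Let $e_1,\ldots,e_4$ be the standard basis of $\R^4$, and put
\[
\alpha=\operatorname{diag}(1,-1,-1,1)^\varepsilon,\qquad \beta=\operatorname{diag}(-1,1,-1,1)^\varepsilon.
\]
Let $E$ be the quotient of $\R^2\times S^3$ by the group $\Z^2=\langle x,y\rangle$, which acts by
\[
x(z_1,z_2,p)=(z_1+1,z_2,\alpha p),\qquad y(z_1,z_2,p)=(z_1,z_2+1,\beta p).
\]
This is an oriented $S^3$-bundle over $T^2$, with a section $T$ given by $p=e_4$. We have $\pi_1(E)=\Z^2$ and $H_2(E)=\Z[T]$, and $H_3(E)\cong\Z$ is generated by the fiber. When $\varepsilon=1$, the normal bundle of $T$ is the sum of the three nontrivial real line bundles over $T^2$, and the second Stiefel--Whitney class of this sum is nonzero. So in both cases
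\[
w_2(E)[T]=\varepsilon.
\]

The fields $X=\partial/\partial z_1$ and $Y=\partial/\partial z_2$ form a pair on $E$ without singular points. The stabilizer of $e_1$ in $\Z^2$ is $\langle x,(1+\varepsilon)y\rangle$, and that of $e_2$ is $\langle(1+\varepsilon)x,y\rangle$. Let $R_1$ and $R_2$ be the images in $E$ of the products of $\R^2$ with small open balls around $e_1$ and $e_2$. They are disjoint. The flow of $Y$ is a free circle action on $R_1$, with orbits in the class $(1+\varepsilon)y$. The flow of $X$ is a free circle action on $R_2$, with orbits in the class $(1+\varepsilon)x$.

Apply Corollary \ref{C:loop} to a loop of class $x$ in $R_1$, and to a loop of class $y$ in $R_2$. We obtain a pair without singular points, and disjoint domains $U_1$ and $U_2$ whose orbits are in the classes $x$ and $y$. The fundamental group of $U_2$ is $\langle(1+\varepsilon)x,y\rangle$, which contains $mx$.

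Now apply Lemma \ref{L:loop} to $U_2$ and a loop of class $mx$, and clear $U_2''$ of singular points by Lemma \ref{L:change}(2). The core of the resulting $N$ is a torus $T'$ whose $\theta_1$-circles are in the class $y$, and whose $\theta_2$-circles are in the class $mx$. Thus $[T']=\pm m[T]$. Perform the surgery of Lemma \ref{L:torus} along $T'$, and call the result $Z(m,\varepsilon)$.

\begin{proposition}\label{P:torsion} With $U_1$ as attaching domain, $Z(m,0)$ is a block for $\bM_m$, and $Z(2^j,1)$ is a block for $\bX_j$. In both cases the singular points lie in a domain of defect two that is disjoint from $U_1$.
\end{proposition}

\begin{proof} The last claim is Lemma \ref{L:torus}. Write $Z=Z(m,\varepsilon)$, and let $C$ be the exterior of $T'$ in $E$. Since $T'$ has codimension three, $\pi_1(C)=\Z^2$. The surgery kills $y$, so $\pi_1(Z)\cong\Z$ is generated by $x$. This is the first condition for a block.

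The Thom isomorphism gives $H_2(E,C)=0$ and $H_3(E,C)\cong\Z$. The map $H_3(E)\to H_3(E,C)$ is the intersection number with $T'$, and it takes the value $\pm m$ on the fiber. We obtain an exact sequence
\[
0\to\Z/m\to H_2(C)\to H_2(E)=\Z\to 0.
\]
Consider the Mayer--Vietoris sequence of $Z=C\cup(D^2\times S^1\times S^2)$. The group $H_1(\partial C)$ injects into $H_1(C)$. The group $H_2(\partial C)$ is generated by the meridian sphere and by a parallel copy of $T'$. The sphere generates $H_2(D^2\times S^1\times S^2)$, and the torus bounds in that piece. It follows that $H_2(Z)$ is the quotient of $H_2(C)$ by the class of the parallel torus. This class maps to $\pm m\in H_2(E)$, so there is an exact sequence
\[
0\to\Z/m\to H_2(Z)\to\Z/m\to 0.
\]
The group $H_2(C)$ surjects onto both $H_2(Z)$ and $H_2(E)$, compatibly with $w_2$. Hence $w_2(Z)$ is nonzero on $H_2(Z)$ exactly when $\varepsilon=1$.

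It remains to identify the extension. Regard $S^5$ as the Hopf bundle over $\CP^2$, and form its sum with $Z$ along $U_1$. By Lemma \ref{L:sum}, this is a simply connected manifold with second homology group $H_2(Z)$. By Theorem \ref{T:barden}, this finite group has the form $F\oplus F$ or $F\oplus F\oplus\Z/2$. Its order $m^2$ is a square, so it has the first form. It is generated by two elements, so $F$ is cyclic. Thus $H_2(Z)\cong(\Z/m)^2$. Any two nonzero homomorphisms $(\Z/2^j)^2\to\Z/2$ differ by an automorphism, and the second condition for a block follows.
\end{proof}

\subsection{The Wu summand}\label{S:5.2} Let $\tau$ be complex conjugation on $\CP^2$. It preserves the orientation, and its mapping torus
\[
Q=(\R\times\CP^2)/\big((t+1,z)\sim(t,\tau z)\big)
\]
is the Dold manifold $P(1,2)$ of \cite{Do}. The group $\pi_1(Q)\cong\Z$ is generated by the class $c$ of the circle through a real point. By the Wang sequence, $H_2(Q)\cong\Z/2$ is generated by a projective line, and $w_2$ is nonzero on this line.

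Let $X=\partial_t$. Let $Y$ generate, with period one, the action of the real group $SO(2)$ on the first two homogeneous coordinates. This action commutes with $\tau$, so $(X,Y)$ is a pair on $Q$. The zeros of $Y$ in $\CP^2$ are the real point $[0:0:1]$ and the two conjugate points $[1:\pm i:0]$, and each has index $+1$. So the singular set consists of two circles, in the classes $c$ and $c^2$.

We straighten $X$ near the first circle. Write the affine coordinates at $[0:0:1]$ as $u+iv_0$, with $u,v_0\in\R^2$, and let $v$ be the vector $v_0$ rotated through the angle $\pi t$. Then $(t,u,v)\in S^1\times\R^4$ are coordinates on a neighborhood of the circle, and
\[
X=\partial_t+\tfrac12\rho_v,\qquad Y=\rho_u+\rho_v.
\]
Here $\rho_u$ and $\rho_v$ generate the rotations of $u$ and $v$ with period one. Put $w=(|u|^2+|v|^2)^{1/2}$, and replace $X$ by
\[
g(w)\,\partial_t+h(w)\,\rho_v,
\]
where $g>0$, and where $(g,h)$ equals $(1/2,0)$ for $w\leq 1$ and $(1,1/2)$ for $w\geq 2$. The new field commutes with $Y$, and the singular set is the same as before.

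There are now two disjoint domains of period two. The first one is $\{w<1\}$, with orbits in the class $c$. The second one is the complement in $Q$ of $\{w\leq 2\}$ and of $S^1\times\RP^2$, with orbits in the class $c^2$. Each contains one singular circle and has defect one. Let $Q'$ be the sum along these two domains. The merged domain $U$ has defect zero, so Lemma \ref{L:change}(2) gives a pair on $Q'$ without singular points.

\begin{proposition}\label{P:wu} The manifold $Q'$ carries a pair without singular points that makes it a block for $\bX_{-1}$.
\end{proposition}

\begin{proof} For small $\eta>0$, consider
\[
V=\{|u|\leq 1/2,\ 1-\eta\leq w\leq 2+\eta\}.
\]
The pair has not been changed on $V$ since $X$ was straightened, and $v\neq 0$ there. So $V$ has coordinates $(t,\arg v)\in T^2$, $u$ and $w$. It is a wall for $U$, with $a=g\,\partial_t+h\rho_v$, $b=\rho_v$ and $\kappa=1$. As in Section \ref{S:4.1}, a crossing loop has intersection number $\pm 1$ with the neck. Proposition \ref{P:wall} gives a pair without singular points, and a domain whose orbits are freely homotopic to such a loop.

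By Lemma \ref{L:sum}, we have
\[
\pi_1(Q')=\langle c,s\mid scs^{-1}=c^2\rangle.
\]
This group is solvable. Its abelianization is $\Z$, and it is generated by the crossing loop. The quotient by the normal closure of that loop is both solvable and perfect, and hence trivial. Finally, $[c]-2[c]$ has infinite order in $H_1(Q)$. So Lemma \ref{L:sum}(2) shows that $H_2(Q')\cong\Z/2$ and that $w_2$ is nonzero on it.
\end{proof}

\subsection{The main theorem}\label{S:5.3} Each block uses up two units of defect, but the blocks of Section \ref{S:5.1} return two units in another domain. This allows us to add any number of them.

\begin{theorem}\label{T:main} For a closed simply connected 5-manifold $M$, the following are equivalent.
\begin{enumerate}
\item $M$ carries two commuting, everywhere independent vector fields.
\item $M$ carries two everywhere independent vector fields.
\item $b_2(M)$ is odd.
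\end{enumerate}
\end{theorem}

\begin{proof} Clearly (1) implies (2), and (2) implies (3) by Theorem \ref{T:atiyah}. Suppose that $k=b_2(M)$ is odd. By Theorem \ref{T:barden}, we can write
\[
M=M_0\#L_1\#\cdots\#L_s,
\]
where $M_0$ is simply connected with $H_2(M_0)\cong\Z^k$, and where each $L_i$ is some $\bM_m$ with $m<\infty$, some $\bX_j$ with $0<j<\infty$, or $\bX_{-1}$. The Wu manifold occurs at most once. If it does occur, we take it to be $L_1$.

The manifold $M_0$ is a circle bundle over $W=(k+1)\CP^2$. Indeed, the bundle with a primitive Euler class $e$ is simply connected. Its second homology group is the kernel of $e\colon H_2(W)\to\Z$, and its $w_2$ is the restriction of $w_2(W)$. In the standard basis, $e=(1,\ldots,1)$ gives a spin manifold, and $e=(1,0,\ldots,0)$ gives one that is not spin. By Theorem \ref{T:barden}, one of the two is $M_0$. By Example \ref{E:bundle}, $M_0$ is a domain of defect $k+3$. This number is even and at least four.

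We claim that each $M_i=M_0\#L_1\#\cdots\#L_i$ carries a pair with the following property: the singular points lie in finitely many disjoint domains of even nonnegative defect, and one of these domains has defect at least two. We have just seen this for $i=0$. To pass from $M_{i-1}$ to $M_i$, choose a domain of defect at least two in this family, and form its sum with the block for $L_i$. By Lemma \ref{L:block} the result is $M_i$, and the chosen domain loses two units of defect. If $L_i=\bX_{-1}$, then $i=1$. The block of Proposition \ref{P:wu} has no singular points, and we are left with one domain, of defect $k+1\geq 2$. Otherwise, the block of Proposition \ref{P:torsion} contributes one new domain, of defect two. The claim follows.

Applying Theorem \ref{T:remove} to each of these domains in $M_s=M$, we obtain a pair without singular points.
\end{proof}

\begin{corollary}\label{C:rank} Let $M$ be a closed simply connected 5-manifold. If $b_2(M)$ is even, then $M$ has rank one. If $b_2(M)$ is odd and $w_2(M)$ has no integral lift, then $M$ has rank two. In the remaining case the rank is two or three.
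\end{corollary}

\begin{proof} The rank is at least one, because $\chi(M)=0$. It is at most three, because a closed orientable 5-manifold with a locally free action of $\R^4$ is a torus bundle over a torus \cite{CR}. If there are three independent vector fields, then their orthogonal complement is an oriented plane bundle, whose Euler class is an integral lift of $w_2(M)$. The rest is Theorem \ref{T:main}.
\end{proof}

\section{Open questions}\label{S:6}

The first question concerns the ambiguity in Corollary \ref{C:rank}. The second asks whether the fundamental group matters in Theorem \ref{T:main}.

\begin{question} Does $\R^3$ act locally freely on $S^2\times S^3$, or on any other closed simply connected 5-manifold?
\end{question}

\begin{question} Does every closed orientable 5-manifold of span at least two have rank at least two?
\end{question}

\begin{thebibliography}{99}

\bibitem{As} D. Asimov, \emph{Round handles and non-singular Morse--Smale flows}, Ann. of Math. (2) 102 (1975), 41--54.

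\bibitem{At} M. F. Atiyah, \emph{Vector fields on manifolds}, Arbeitsgemeinschaft f\"ur Forschung des Landes Nordrhein-Westfalen, Heft 200, Westdeutscher Verlag, Cologne, 1970.

\bibitem{Ba} D. Barden, \emph{Simply connected five-manifolds}, Ann. of Math. (2) 82 (1965), 365--385.

\bibitem{CR} G. Chatelet and H. Rosenberg, \emph{Manifolds which admit $\R^n$ actions}, Publ. Math. Inst. Hautes \'Etudes Sci. 43 (1974), 245--260.

\bibitem{CG} J. Cheeger and M. Gromov, \emph{Collapsing Riemannian manifolds while keeping their curvature bounded. I}, J. Differential Geom. 23 (1986), 309--346.

\bibitem{Do} A. Dold, \emph{Erzeugende der Thomschen Algebra $\mathfrak{N}$}, Math. Z. 65 (1956), 25--35.

\bibitem{Li} E. L. Lima, \emph{Commuting vector fields on $S^3$}, Ann. of Math. (2) 81 (1965), 70--81.

\bibitem{PP} G. P. Paternain and J. Petean, \emph{Minimal entropy and collapsing with curvature bounded from below}, Invent. Math. 151 (2003), 415--450.

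\bibitem{Ro} H. Rosenberg, \emph{The rank of $S^2\times S^1$}, Amer. J. Math. 87 (1965), 11--24.

\bibitem{RRW} H. Rosenberg, R. Roussarie and D. Weil, \emph{A classification of closed orientable 3-manifolds of rank two}, Ann. of Math. (2) 91 (1970), 449--464.

\bibitem{Sm} S. Smale, \emph{On the structure of 5-manifolds}, Ann. of Math. (2) 75 (1962), 38--46.

\bibitem{TV} F.-J. Turiel and A. Viruel, \emph{On the rank of a product of manifolds}, C. R. Math. Acad. Sci. Paris 354 (2016), 1023--1025.

\end{thebibliography}

\end{document}
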